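\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bv}{\bar v}
\newcommand{\bw}{\bar w}
\newcommand{\su}{\mathsf u}

\title{Relative entropy beyond shock formation and the zero-viscosity limit\\ of hyperbolic-parabolic systems to $BV$ solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

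\begin{document}
\maketitle

\begin{abstract}
\noindent
The relative entropy estimate of Christoforou and Tzavaras justifies the zero-viscosity limit of a symmetrizable hyperbolic-parabolic system while the limit solution is Lipschitz. For genuinely nonlinear systems of two equations in one space dimension, we obtain an estimate that persists through the formation and interaction of shocks. Under growth and structural hypotheses that allow degenerate and nonsymmetric viscosity matrices, the viscous solutions converge at an algebraic rate to the entropy solution of small total variation. No uniform $L^\infty$ or $BV$ bound on them is assumed. The result covers the isentropic Navier--Stokes equations with constant viscosity. For any number of equations, we obtain an analogous estimate for a weak extremal shock.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the limit $\eps\to0$ in one-dimensional systems
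$\del_tA(u)+\del_xF(u)=\eps\del_x(B(u)\del_xu)$
whose hyperbolic part is symmetrizable. In the conserved variables $v=A(u)$ such a system reads
\begin{equation}\label{visc}
\del_tv+\del_xf(v)=\eps\,\del_x\big(\cB(v)\del_xw\big),\qquad w=\nabla\eta(v).
\end{equation}
Here $v$ ranges over an open convex set $\cV\subset\R^n$, $n\ge2$, all functions are smooth, and $(\eta,q)$ is an entropy pair with $\nabla^2\eta>0$ for the limit system
\begin{equation}\label{hyp}
\del_tv+\del_xf(v)=0 .
\end{equation}
With $\bw=\nabla\eta(\bv)$, the relative entropy of Dafermos \cite{Da} and DiPerna \cite{Di} and its flux are
\[
\eta(v|\bv)=\eta(v)-\eta(\bv)-\bw\cdot(v-\bv),\qquad
q(v|\bv)=q(v)-q(\bv)-\bw\cdot(f(v)-f(\bv)).
\]
We also write $f(v|\bv)=f(v)-f(\bv)-\nabla f(\bv)(v-\bv)$, and define $w(v|\bv)$ in the same way.

Christoforou and Tzavaras \cite[Theorem 2.2]{CT} proved, on a torus of any dimension and for possibly degenerate viscosity, that $\int\eta(v^\eps|\bv)\,dx\le C(E_0+\eps)$, where $E_0$ is the relative entropy of the data. The constant depends on the Lipschitz norm of $\bv$, so the estimate ends when the first shock appears. The purpose of this article is to go past that time.

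Fix $v_*\in\cV$ and a small closed ball $\cU\subset\cV$ centered at $v_*$. Let $\lambda_1\le\dots\le\lambda_n$ be the characteristic speeds. We use the following hypotheses.
\begin{enumerate}
\item[(N)] \emph{The speeds $\lambda_1,\lambda_n$ are simple and genuinely nonlinear in $\cU$. Their right eigenvectors are normalized by $\nabla\lambda_i\cdot r_i=1$, and $\ell_i=\nabla^2\eta\,r_i$ are the left eigenvectors.}
\item[(A)] \emph{For some $p\in(1,2]$, $\ |f(v)|+|v|^p\le C(1+\eta(v|v_*))$ on $\cV$.}
\item[(B)] \emph{There are a constant orthogonal projection $\Pi$ and a continuous function $m$, with $0<c\le m(v)\le C(1+\eta(v|v_*))$, such that}
\[
\cB=\Pi\cB\Pi,\qquad \xi\cdot\cB\xi\ge m|\Pi\xi|^2,\qquad|\cB|\le Cm .
\]
\item[(C)] \emph{There are $\lambda_1(v_*)<c_-\le c_+<\lambda_n(v_*)$ such that, for $v\in\cV$, $\bv\in\cU$ and $\eta=\eta(v|\bv)$,}
\[
c_-\eta-C|\Pi(w-\bw)|^2(1+\eta)\le q(v|\bv)\le c_+\eta+C|\Pi(w-\bw)|^2(1+\eta).
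\]
\item[(R)] \emph{$\ell_i(\bv)\cdot f(v|\bv)\ge0$ for $v\in\cV$, $\bv\in\cU$ and $i=1,n$.}
\end{enumerate}

Our main result, Theorem \ref{thm:BV}, concerns $n=2$. If $\bv$ is the entropy solution whose data have small total variation and equal $v_*$ outside a bounded interval, and $E_0\le1$, then on every finite time interval
\begin{equation}\label{main}
\sup_{t\le T}\int_\R\eta(v^\eps|\bv)\,dx\le C\big(E_0^{1/2}+\eps^\alpha\big),\qquad \alpha=\frac1{16p'+2},\quad p'=\frac p{p-1}.
\end{equation}
The exponent of $E_0$ is optimal. Theorem \ref{thm:shock} gives, for every $n$ and without (R), an estimate of the same kind when $\bv$ is a weak shock of the first or last family. Corollary \ref{cor:NS} applies \eqref{main} to isentropic gas dynamics with pressure $\rho^\gamma$, $\gamma>1$, and any viscosity coefficient satisfying $c\le m(\rho)\le C(1+\rho^\gamma)$.

Convergence to $BV$ solutions was proved by Bianchini and Bressan \cite{BB} for the identity viscosity matrix. Haspot and Jana \cite{HJ} obtain uniform $BV$ bounds for nonsingular matrices that commute with $\nabla f$. For the Navier--Stokes equations with constant viscosity, Chen and Perepelitsa \cite{CP} obtained subsequential convergence to a finite-energy entropy solution, without identifying the limit. The closest work to ours is that of Chen, Kang and Vasseur \cite{CKaV}. They prove convergence to the small $BV$ solution when $m(\rho)\simeq1+\rho^k$, with $k\ge\gamma-1$ in a restricted range. Meng and Vasseur \cite{MV} add an outflow boundary and allow degeneracy at vacuum, under the same growth at large density. Both proofs rest on the Bresch--Desjardins entropy, which is particular to that system. They exclude constant viscosity and state no rate. For general systems with positive definite $\cB$, Kwon, Meng and Vasseur \cite{KMV} treat a weak extremal shock under perturbations that are small in $H^1$ at fixed viscosity.

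Several parts of our argument are borrowed. The comparison with a shifted and weighted viscous shock, and its reduction to a nonlinear Poincar\'e inequality, are due to Kang and Vasseur \cite{KV}. The splitting of the entropy variables according to the viscosity appears in \cite{KMV}. Front tracking with shifts and weights was introduced for bounded solutions of \eqref{hyp} with strong traces by Chen, Krupa and Vasseur \cite{CKrV}. Chen, Faile and Krupa \cite{CFK} made it quantitative by estimating the shifts through the dissipation and applying the $L^1$ theory.

The main new ingredient is a nonlinear corrector for the relative entropy at a shock. When $\cB$ is degenerate, the dissipation does not control a large concentration of the undiffused variables far out in a tail of the viscous profile. We regard the profile as a continuum of infinitesimal fronts. The corrector returns such a front to the center of the layer whenever too much relative entropy lies between the two. This gives a contraction estimate for arbitrarily large perturbations from the single entropy $\eta$. It also confines each layer to a short interval, which permits a simple front tracking scheme without non-physical waves.

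We do not settle the $BV$ problem for $n\ge3$, we do not remove (R) from \eqref{main}, and we do not expect $\alpha$ to be optimal. As in \cite{CT}, the viscous solutions are taken as given.

Section \ref{sec:id} discusses the hypotheses and records the basic identity. Section \ref{sec:shock} treats one shock, Section \ref{sec:BV} proves \eqref{main}, and Section \ref{sec:gas} contains the application to gases. Some elementary inequalities are collected in Appendix \ref{app}.

\section{Relative entropy with respect to a step function}\label{sec:id}

\subsection{The hypotheses}

Hypothesis (A) follows from the growth conditions (A$_2$) and (A$_4$) of \cite{CT}. Hypothesis (B) combines a form of their dissipativity condition (H$_5$) with the constancy of the null space familiar from \cite{KS}. It asks for neither symmetry of $\cB$ nor any commutation with $\nabla f$. Hypothesis (C) is a global version of the Kawashima condition for the extremal fields, and it holds automatically when $\Pi=I$ and $\cV=\R^n$ (Lemma \ref{lem:auto}). Hypothesis (R) is a weaker form of the convexity assumption (d) in \cite{CKrV}. It is used only for rarefactions.

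By a \emph{classical solution} of \eqref{visc} on $[0,T]$ we mean a smooth solution with values in a compact subset of $\cV$, which differs by an element of $C([0,T];H^2(\R))$ from a smooth function of $x$ that is constant near $\pm\infty$. The compact set and the norms may depend on $\eps$ in any way. We usually write $v$ for $v^\eps$.

\subsection{The identity}

For a constant $\bv$, classical solutions satisfy
\begin{equation}\label{local}
\del_t\eta(v|\bv)+\del_x\big[q(v|\bv)-\eps(w-\bw)\cdot\cB w_x\big]=-\eps\,w_x\cdot\cB w_x .
\end{equation}
If $\bv$ depends on $x$, the right side has the additional term
\begin{equation}\label{extra}
-\bw_x\cdot\big[f(v)-f(\bv)-\eps\cB w_x\big].
\end{equation}
A \emph{front} is a curve $X(t)$ separating constant states $v_\pm$ with constant weights $a_\pm>0$. Set
\begin{gather*}
K(v)=a_-\eta(v|v_-)-a_+\eta(v|v_+),\qquad \cJ=(a_+\cP_+-a_-\cP_-)\big|_{x=X},\\
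\cP_\pm=q(v|v_\pm)-\dot X\eta(v|v_\pm)-\eps(w-w_\pm)\cdot\cB w_x .
\end{gather*}
If $\psi$ and $a$ are step functions that jump across finitely many ordered fronts, and $\psi$ has the same end states as $v$, then
\begin{equation}\label{step}
\frac d{dt}\int a\,\eta(v|\psi)\,dx=\sum_k\cJ_k-\eps\int a\,w_x\cdot\cB w_x\,dx .
\end{equation}
The terms $\cJ_k$ contain point values of $v$ and $w_x$. We shall dispose of each of them by adding a corrector that depends on $v$ only in an interval of length $h$ next to the front. We call this interval the \emph{slot} of the front. It is $J=[X-h,X]$ for the first family and $J=[X,X+h]$ for the last.

\section{Relative entropy for a weak extremal shock}\label{sec:shock}

In this section $n$ is arbitrary and (N), (A), (B), (C) hold. A 1-shock of strength $s>0$ is a Rankine--Hugoniot triple $(v_-,v_+,\sigma)$ on the Lax curve, so that $v_+=v_--s\,r_1(v_-)+O(s^2)$ and $\sigma=\lambda_1(v_-)+O(s)$. Only these expansions will be used. We put $\varsigma=s+|v_--v_*|$ and $N(V)=\min(|V|,V^2)$.

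\begin{proposition}\label{prop}
For every sufficiently large $\Lambda$ there are $c,C>0$ with the following property. Consider a 1-shock with $\varsigma\le\Lambda^{-2}$, and let
\[
a_-\in[1,2],\qquad a_+=a_-e^{-\Lambda s},\qquad 0<\omega\le\Lambda^{-2},\qquad h\ge C\eps s^{-1}\log(1/\omega).
\]
For each classical solution there are a $C^1$ function $\cC(t,X)$ and a continuous function $V(t,X)\le\frac14(\lambda_2-\lambda_1)(v_*)$ such that
\begin{equation}\label{size}
-\int_JK(v)\,dx-Csh\le\cC\le Csh ,
\end{equation}
and such that, along every solution of $\dot X=\sigma+V(t,X)$,
\begin{equation}\label{contr}
\cJ+\frac{d\cC}{dt}-\eps a_-\int_Jw_x\cdot\cB w_x\,dx\le-c\,sN(V)+Cs\omega .
\end{equation}
\end{proposition}

The reflection $x\mapsto-x$ gives the statement for $n$-shocks. There the roles of $a_\pm$ are exchanged, $K$ is replaced by $-K$, and $V\ge-\frac14(\lambda_n-\lambda_{n-1})(v_*)$.

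In the proof we normalize $a_-=1$. Until $\Lambda$ is fixed in Section \ref{sec:shift}, the constants $c,C$ depend only on the system and on $v_*$. We write
\[
\phi(y)=y(1-y),\quad L=\log(1/\phi),\quad \ell=\ell_1(v_*),\quad\nu=\ell\cdot r_1(v_*)>0,\quad b=\ell\cdot\cB(v_*)\ell .
\]

\subsection{The viscous profile}

The following lemma is a version of the constructions in \cite{MP,Pe}.

\begin{lemma}\label{lem:profile}
We have $b>0$. For small $\varsigma$ there are a $C^2$ curve $\Gamma:[0,1]\to\cU$ from $v_-$ to $v_+$ and a continuous function $\beta$ such that, with $W=\nabla\eta(\Gamma)$,
\begin{gather}
g:=f(\Gamma)-f(v_-)-\sigma(\Gamma-v_-)=\beta\,\cB(\Gamma)W',\label{profile}\\
W'=-s(\ell+o(1)),\qquad\beta=\frac{\nu s}{2b}\,\phi\,(1+o(1)),\qquad|g|\le Cs^2\phi,\qquad|g'|\le Cs^2 .\notag
\end{gather}
Here $o(1)\to0$ uniformly as $\varsigma\to0$.
\end{lemma}

\begin{proof}
Take $\bv=v_*$ and $w=w_*+\tau\ell$ in (C). Since $q=\lambda_1(v_*)\eta+O(\tau^3)$, it follows that $\Pi\ell\neq0$, and so $b>0$.

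Consider $\cB w_x=g(w):=f(v)-f(v_-)-\sigma(v-v_-)$, with parameters $(v_-,\sigma)$ near $(v_*,\lambda_1(v_*))$. At the base point,
\[
\del_wg=S:=(\nabla f-\lambda_1)(\nabla^2\eta)^{-1}
\]
is symmetric and nonnegative, with kernel $\R\ell$. It is therefore positive definite on $\ker\Pi$, and the constraint $(I-\Pi)g=0$ determines $(I-\Pi)w$. What remains is an ordinary differential equation on the range of $\Pi$. Its linearization is $\cB^{-1}S_1$, where the Schur complement $S_1$ is symmetric and nonnegative, with kernel $\R\Pi\ell$. Zero is an algebraically simple eigenvalue, because $S_1\xi=\cB\ell$ would imply $b=0$. Any other eigenvalue equals $\xi^*S_1\xi/\xi^*\cB\xi$ for its eigenvector $\xi$, and so has positive real part.

The center manifold theorem with parameters now gives a $C^3$ family of invariant curves $\tau\mapsto w(\tau)$ containing all nearby equilibria. We may arrange $w(0)=w_-$ and $w_\tau=\ell+o(1)$. Then $w_+$ corresponds to $\tau_+=-s(1+o(1))$. The function $\ell\cdot g$ vanishes at $0$ and $\tau_+$, and its second derivative is $\ell\cdot\nabla^2f(r_1,r_1)+o(1)=\nu+o(1)$. The flow on the curve is thus
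\[
\tau_x=\frac{\ell\cdot g}{\ell\cdot\cB w_\tau}=\frac{\nu+o(1)}{2b}\,\tau(\tau-\tau_+).
\]
Put $\tau=y\tau_+$ and $\beta=y_x$. The bounds on $g$ follow from $g(0)=g(1)=0$ and $|g''|\le Cs^2$, in the variable $y$.
\end{proof}

\subsection{The corrected identity}

Let $a(y)=e^{-\Lambda sy}$. For $y\in[0,1]$ define an entropy pair by
\[
k_y(v)=a\big[\Lambda\eta(v|\Gamma)+s^{-1}W'\cdot(v-\Gamma)\big],\qquad
j_y(v)=a\big[\Lambda q(v|\Gamma)+s^{-1}W'\cdot(f(v)-f(\Gamma))\big],
\]
where $a,\Gamma,W'$ are evaluated at $y$. These are the $y$-derivatives of $a\eta(v|\Gamma)$ and $aq(v|\Gamma)$, divided by $-s$. Hence
\[
K=s\int_0^1k_y\,dy,\qquad\cJ=s\int_0^1P_y\big|_{x=X}\,dy,\qquad P_y:=\dot Xk_y-j_y+\eps\nabla k_y\cdot\cB w_x .
\]
By Lemma \ref{lem:rel} and $s\le\Lambda^{-2}$, for all $y,\hat y\in[0,1]$,
\begin{equation}\label{kbound}
c\Lambda\,\eta(v|\Gamma(\hat y))-C/\Lambda\le k_y(v)\le C\Lambda\,\eta(v|\Gamma(\hat y))+C/\Lambda .
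\end{equation}

Let $I=[\omega,1-\omega]$ and $I_0=[\frac14,\frac34]$. For $y\in I$ set
\[
x(y)=X-\frac h2+\eps\int_{1/2}^y\frac{d\hat y}{\beta(\hat y)} .
\]
The assumption on $h$ ensures that $x(y)\in J$. Define
\[
M_y(\hat y)=\int_{x(\hat y)}^Xk_y(v)\,dx,\qquad\bar M_y=2\int_{I_0}M_y(\hat y)\,d\hat y,\qquad T_y=M_y(y)-\bar M_y\quad(y\in I).
\]
Fix a continuous $\chi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $\Phi_y(T)=T$ for $y\in I_0$, let $\Phi_y=0$ for $y\notin I$, and otherwise let
\[
\Phi_y(T)=\int_0^T\chi\Big(\frac{s\sqrt{\phi(y)}}{\eps\Lambda}\,\tau\Big)d\tau .
\]
The corrector is
\begin{equation}\label{corrector}
\cC=-s\int_0^1\big[\bar M_y+\Phi_y(T_y)\big]dy .
\end{equation}
Since $\Phi_y(T)$ lies between $0$ and $T$, the bracket is an average of values $M_y(\hat y)$. As $k_y\ge-C$, each such value lies between $-Ch$ and $\int_Jk_y\,dx+Ch$. This proves \eqref{size}.

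Put $\theta(y)=\Phi_y'(T_y)\in[0,1]$, and let $\mu\ge2\omega$ be the measure of $\{y\in[0,1]:\theta(y)<1\}$. Define a probability measure $\pi$ by
\[
\int F\,d\pi=\int_I\theta(y)F(y,y)\,dy+2\int_0^1\!\!\int_{I_0}(1-\theta(y))F(y,\hat y)\,d\hat y\,dy .
\]
We call the two terms the diagonal and off-diagonal parts of $\pi$. The chain rule and the balance law for $k_y$ give
\[
\frac{d\cC}{dt}=-s\int\frac{dM_y(\hat y)}{dt}\,d\pi,\qquad
\frac{dM_y(\hat y)}{dt}=\big[P_y\big]_{x(\hat y)}^X-\eps\Lambda a(y)\int_{x(\hat y)}^Xw_x\cdot\cB w_x\,dx .
\]
The values at $X$ cancel $\cJ$. The dissipation at the point $x(\xi)$ is left with the coefficient
\[
\tilde a(\xi)=1-\Lambda s\int\mathbf 1_{\{\hat y<\xi\}}\,a(y)\,d\pi,\qquad\text{where}\quad\tilde a\ge\tfrac12,\quad|\tilde a-a|\le\Lambda s\mu .
\]
On the rest of $J$ its coefficient is also positive, and we discard that part.

From now on we regard the solution as a function on $I$ through $x(\cdot)$, and a prime denotes the derivative in this variable. Thus $\eps w_x=\beta w'$. The left side of \eqref{contr} is at most
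\begin{equation}\label{YR}
s\big[(\dot X-\sigma)Y+\cR\big],
\end{equation}
where
\[
Y=\int k_y\,d\pi,\qquad
\cR=\int\big[\sigma k_y-j_y+\beta\,\nabla k_y\cdot\cB w'\big]d\pi-\frac1s\int_I\tilde a\,\beta\,w'\cdot\cB w' .
\]
In the integrals against $\pi$, the solution and $\beta$ are evaluated at $\hat y$. Both $Y$ and $\cR$ are continuous functions of $(t,X)$, and neither involves $\dot X$.

\subsection{Estimates in the layer}

On $I$ we abbreviate $\eta=\eta(v|\Gamma)$, $q=q(v|\Gamma)$ and $z=w-W$. Let
\[
e=\int_I\theta\eta,\qquad D=\int_I\phi\,(1+\theta m)\,|\Pi z'|^2 .
\]
The third inequality in the next lemma is the reason for the truncation.

\begin{lemma}\label{lem:tails}
For large $\Lambda$ we have $Y\ge-C/\Lambda$. If $Y\le1/\Lambda$, then
\[
e\le C\Lambda^{-2},\qquad\mu\le2\omega+Ce^2,\qquad\int_I\theta\eta L\le Ce^{3/4},\qquad|\Pi z|^2\le C(D+e)L\ \text{ on }I .
\]
\end{lemma}

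\begin{proof}
By \eqref{kbound}, $Y\ge c\Lambda e-C/\Lambda$. This gives the lower bound on $Y$ and the bound on $e$.

For $y\in I\setminus I_0$, let $G(y)$ be the integral of $\eta/\phi$ over the interval between $I_0$ and $y$. We have $dx\simeq\eps\,dy/(s\phi)$, and $\theta=1$ on $I_0$. Hence \eqref{kbound} yields
\[
cG(y)-C\Lambda^{-2}L(y)\le\frac{s|T_y|}{\eps\Lambda}\le C(G(y)+e)+C\Lambda^{-2}L(y).
\]
Since $L\le C\phi^{-1/2}$, for large $\Lambda$ it follows that
\begin{equation}\label{dich}
\theta(y)>0\ \Longrightarrow\ G(y)\le C\phi(y)^{-1/2},\qquad
\theta(y)<1\ \Longrightarrow\ G(y)+e\ge c\,\phi(y)^{-1/2}.
\end{equation}

Suppose that $\theta<1$ somewhere in $I$. Let $\tau$ be the supremum of $\phi$ on that set, attained at a point $y_0$ of its closure. Between $I_0$ and $y_0$ we have $\theta=1$ and $\phi\ge\tau$, so $G(y_0)\le e/\tau$. The second implication in \eqref{dich} gives $\tau\le Ce^2$. Therefore $\mu\le2\omega+4\tau\le2\omega+Ce^2$.

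Next divide each component of $I\setminus I_0$ into blocks $2^{-j-1}<\phi\le2^{-j}$. In each block, apply the first implication at the outermost point of the closure of $\{\theta>0\}$. The integral of $\theta\eta$ over the block is then at most $C2^{-j/2}$. Summation gives $\int_I\theta\eta L^4\le C$, and H\"older's inequality gives $\int_I\theta\eta L\le Ce^{3/4}$.

Finally, some $y_1\in I_0$ has $\eta(y_1)\le2e$. Since $e$ is small, $|z(y_1)|^2\le Ce$. By the Cauchy--Schwarz inequality, $|\Pi z(y)-\Pi z(y_1)|^2\le CDL(y)$.
\end{proof}

\begin{lemma}\label{lem:core}
If $\Lambda$ is sufficiently large and $Y\le1/\Lambda$, then $\cR\le\sqrt\Lambda\,Y^2+\Lambda^2\omega$.
\end{lemma}

\begin{proof}
{\bf Step 1. The error terms.} On the diagonal, $\nabla k_y=a(\Lambda z+W'/s)$. The symmetry of $\nabla^2\eta\,\nabla f$ and \eqref{profile} give
\begin{align*}
W'\cdot[f(v)-f(\Gamma)-\sigma(v-\Gamma)]&=W'\cdot f(v|\Gamma)+g'\cdot[z-w(v|\Gamma)],\\
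\beta\cB w'&=\beta\cB z'+\beta(\cB-\cB(\Gamma))W'+g .
\end{align*}
Split $\tilde a=\theta a+\theta(\tilde a-a)+(1-\theta)\tilde a$, and group the first term with the diagonal part of $\pi$. We obtain $\cR=\mathcal H-\mathcal D+\cR_1+\cR_2+\cR_3+\cR_4$, where
\begin{align*}
\mathcal H&=-\int_I\theta a\big[\Lambda(q-\sigma\eta)+s^{-1}W'\cdot f(v|\Gamma)\big],\qquad
\mathcal D=\frac1s\int_I\theta a\beta\,z'\cdot\cB z',\\
\cR_1&=\frac1s\int_I\theta\big[a\,g'\cdot w(v|\Gamma)+\Lambda s\,a\beta\,z\cdot\cB z'-\beta(az)'\cdot(\cB-\cB(\Gamma))W'\big],\\
\cR_2&=-\frac1s\int_I\theta\,(a\,g\cdot z)',\qquad
\cR_3=-\frac1s\int_I\big[\theta(\tilde a-a)+(1-\theta)\tilde a\big]\beta\,w'\cdot\cB w',
\end{align*}
and $\cR_4$ is the off-diagonal part of the first integral in $\cR$.

Note that $g=\Pi g$ and $\int_I\theta m\le C$. Lemma \ref{lem:tails} gives
\[
\int_I|\Pi z|^2+\int_I\theta\phi m|\Pi z|^2\le C(D+e).
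\]
Lemmas \ref{lem:profile} and \ref{lem:rel} and the Cauchy--Schwarz inequality then imply $|\cR_1|\le C\Lambda s(D+e)$. In $\cR_2$, write $\theta=1-(1-\theta)$ and integrate the exact derivative:
\[
|\cR_2|\le Cs\omega\max_{\del I}|\Pi z|+Cs\int_I(1-\theta)\big(|\Pi z|+\phi|\Pi z'|\big)\le Cs\sqrt{\mu(D+e)} .
\]
From $c|\Pi z'|^2-Cs^2\le w'\cdot\cB w'\le Cm(s^2+|\Pi z'|^2)$ we get
\[
\cR_3\le-c\int_I(1-\theta)\phi|\Pi z'|^2+C\mu(1+D).
\]
On $I_0$ we have $|\Pi z|^2\le C(1+D)$. There, by (C) and Lemma \ref{lem:rel}, for every label $y$,
\[
|k_y|+|j_y|\le C\Lambda(1+\eta)(1+|\Pi z|^2),\qquad
\beta|\nabla k_y\cdot\cB w'|\le Cm(1+|\Pi z|)(1+|\Pi z'|).
\]
Hence $|\cR_4|\le C\Lambda\mu(1+D)$. We now use $s,\omega\le\Lambda^{-2}$ and the bounds on $e$ and $\mu$, and conclude that
\begin{equation}\label{Rbound}
\cR\le\mathcal H-\mathcal D_1+C\Lambda^{-1}(D+e)+C\Lambda\omega,\qquad
\mathcal D_1:=\mathcal D+c\int_I(1-\theta)\phi|\Pi z'|^2\ge c'D .
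\end{equation}

{\bf Step 2. The entropy flux.} Let $\cB_0$ be the symmetric part of $\cB(v_*)$, and write
\[
z=\zeta\ell+z^\perp,\qquad\zeta=b^{-1}\ell\cdot\cB_0z .
\]
Then $|\zeta|\le C|\Pi z|$, $|\zeta'|\le C|\Pi z'|$ and $z'\cdot\cB_0z'\ge b\zeta'^2$.

As a function of $w-w_*$, the quantity $q(v|v_*)-\lambda_1(v_*)\eta(v|v_*)$ vanishes to second order. Its Hessian is the matrix $S$ from the proof of Lemma \ref{lem:profile}, which is nonnegative with kernel $\R\ell$. Along the integral curve of $r_1$ through $v_*$, with parameter $\tau$, the derivative of this quantity is $(\lambda_1(v)-\lambda_1(v_*))(w-w_*)\cdot r_1=\nu\tau^2+O(\tau^3)$. So its cubic part takes the value $\nu/3$ at $\ell$. Replacing $(v_*,\lambda_1(v_*))$ by $(\Gamma,\sigma)$ changes the expansion by $O(\varsigma|z|^2)$.

Fix a small $\delta_1>0$, depending only on the system, and let $\mathcal N=\{y\in I:|v-\Gamma|\le\delta_1\}$. Put $\mathcal G=|z^\perp|^2$ on $\mathcal N$ and $\mathcal G=\eta$ on $I\setminus\mathcal N$. We claim that
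\begin{equation}\label{flux}
q-\sigma\eta\ge c\,\mathcal G+\tfrac\nu3\zeta^3\mathbf 1_{\mathcal N}-C|\Pi z|^2\eta-C\varsigma\eta .
\end{equation}
On $\mathcal N$ this follows from the expansion, because $|z^\perp||z|^2+|z|^4$ is bounded by a small multiple of $|z^\perp|^2$ plus $C\zeta^4$. Off $\mathcal N$ we have $\eta\ge c$, and it follows from (C).

By Lemma \ref{lem:tails} and H\"older's inequality,
\begin{gather}
\Lambda\int_I\theta|\Pi z|^2\eta\le C\Lambda e^{3/4}(D+e)\le C\Lambda^{-1/2}(D+e),\label{quartic}\\
\Lambda\int_{\mathcal N}\theta|\zeta|^3\le C\Lambda e^{3/4}\Big(\int_I\zeta^6\Big)^{1/4}\le Ce^{1/4}(D+e)^{3/4}.\label{cubic}
\end{gather}

{\bf Step 3. Passage to a limit.} Suppose that the lemma fails along a sequence with $\Lambda\to\infty$. The shock, $\omega$ and the solution may vary along the sequence. Combining \eqref{Rbound}--\eqref{cubic} with $|f(v|\Gamma)|\le C\eta$ and Young's inequality gives
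\begin{equation}\label{compact}
D+\Lambda\int_I\theta\mathcal G+\sqrt\Lambda\,Y^2+\Lambda^2\omega\le Ce .
\end{equation}
In particular $e>0$ and $\mu=o(e)$. The functions $\zeta/\sqrt e$ are bounded by $C\sqrt L$ and are bounded in $H^1_{\rm loc}(0,1)$. Along a subsequence they converge to some $Z$, locally uniformly and weakly in $H^1_{\rm loc}$. We may also assume that $\Lambda\sqrt e\to\tau\in[0,\infty)$.

By \eqref{compact}, the set $I\setminus\mathcal N$ contributes $O(e/\Lambda)$ to the integrals of $\theta\eta$, $\theta|f(v|\Gamma)|$ and $\theta|v-\Gamma|$. On $\mathcal N$, both $\eta$ and $-s^{-1}W'\cdot f(v|\Gamma)$ equal
\[
\tfrac\nu2\zeta^2+O\big(|z^\perp||z|+|\zeta|^3\big)+o(1)|z|^2 .
\]
The remainders integrate against $\theta$ to $o(e)$. Likewise $s^{-1}W'\cdot(v-\Gamma)=-\nu\zeta$ up to a remainder whose integral is $o(\sqrt e)$. The off-diagonal part of $Y$ is $O(\mu)$, and $Y=o(\sqrt e)$ by \eqref{compact}. Dominated convergence in the definitions of $e$ and $Y$ gives
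\begin{equation}\label{constraint}
\frac\nu2\int_0^1Z^2=1,\qquad\tau=\nu\int_0^1Z .
\end{equation}

Outside a set whose measure tends to zero, we have $\theta=1$ and $\eta\le\sqrt e$. At these points $\cB(v)\ge(1-o(1))\cB_0$ as quadratic forms. Weak lower semicontinuity yields $\liminf\mathcal D/e\ge\frac\nu2\int\phi Z'^2$. We divide \eqref{Rbound} by $e$, and use \eqref{flux}, \eqref{quartic} and $\cR>0$. This leads to
\begin{equation}\label{limit}
0\le\int_0^1Z^2-\frac{2\tau}3\int_0^1Z^3-\int_0^1\phi Z'^2 .
\end{equation}

If $\tau=0$, then $Z$ is nonzero and has mean zero, so \eqref{limit} contradicts Lemma \ref{lem:poinc}. If $\tau>0$, set $U=1-\tau Z$. Then \eqref{constraint} says that $\int U^2=1$, and \eqref{limit} becomes
\[
\int_0^1\phi U'^2\le\frac23\Big(\int_0^1U^3-1\Big).
\]
By Lemma \ref{lem:poinc}, the right side is at most $\frac{2\sqrt2}3\int\phi U'^2$. As $2\sqrt2<3$, the function $U$ is constant, and the last display forces $U=1$. Thus $Z=0$, contrary to \eqref{constraint}.
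\end{proof}

\subsection{The shift and convergence to a single shock}\label{sec:shift}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $\cR^+=(\cR-\sqrt\Lambda Y^2-\Lambda^2\omega)_+$, which vanishes when $Y\le1/\Lambda$ by Lemma \ref{lem:core}. Define
\[
V=-2\sqrt\Lambda\,Y-\frac{2\cR^+}{\max(Y,\Lambda^{-1})}.
\]
This function is continuous, and $V\le C/\sqrt\Lambda$ because $Y\ge-C/\Lambda$. For large $\Lambda$ this is the required upper bound. Moreover $VY=-2\sqrt\Lambda Y^2-2\cR^+$, so
\[
VY+\cR\le-\tfrac12|V||Y|+\Lambda^2\omega .
\]
Either $|Y|=|V|/(2\sqrt\Lambda)$ or $Y>1/\Lambda$. With $\Lambda$ now fixed, $|V||Y|\ge cN(V)$ in both cases, and \eqref{contr} follows from \eqref{YR}.
\end{proof}

\begin{theorem}\label{thm:shock}
Let $n\ge2$ and assume {\rm(N), (A), (B), (C)}. Let $\bv$ be a shock of the first or last family, located on $x=\sigma t$, with states $v_\pm$ sufficiently close to $v_*$. Let $v^\eps$ be a classical solution on $[0,T]$ with $E_0=\int\eta(v^\eps(0)|\bv(0))\,dx\le1$. Then, for $\eps\le\eps_0$,
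\[
\sup_{t\le T}\int_\R\eta(v^\eps|\bv)\,dx\le C\big(E_0+\eps\log(1/\eps)\big)^{1/2},
\]
where $\eps_0$ and $C$ depend only on the system, the shock and $T$.
\end{theorem}

\begin{proof}
Consider a 1-shock. Take $a_-=1$, $\omega=\eps$ and $h=C\eps s^{-1}\log(1/\eps)$. Solve $\dot X=\sigma+V(t,X)$, $X(0)=0$, by Peano's theorem. Let $\psi$ jump from $v_-$ to $v_+$ at $X(t)-h$. Integration of \eqref{step} and \eqref{contr}, followed by \eqref{size} at both ends of the time interval, gives
\[
\int\eta(v^\eps(t)|\psi)\,dx+\int_0^tN(V)\,d\tau\le C(E_0+h).
\]
Since $|V|\le N(V)+N(V)^{1/2}$, we get $|X(t)-\sigma t|\le C(E_0+h)^{1/2}$. In particular $X$ exists up to time $T$. The conclusion follows from \eqref{triangle} with $\tau=1$.
\end{proof}

\section{The zero-viscosity limit to $BV$ solutions}\label{sec:BV}

Let $n=2$. We recall three classical facts from \cite{Br}.

First, there are Lax curves $s\mapsto\Psi_i(s)v$. They describe shocks for $s<0$ and are the flow of $r_i$ for $s\ge0$. The maps $\Psi_i(s)$ have Lipschitz constant at most $1+C|s|$.

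Second, Glimm's interaction estimate holds. If two adjacent approaching waves $s',s''$ produce outgoing waves $\hat s_1,\hat s_2$, then
\begin{equation}\label{glimm}
\sum_{i=1}^2\big|\hat s_i-(\text{sum of the incoming strengths of family }i)\big|\le C_0|s's''| .
\end{equation}
Two waves are \emph{approaching} if the left one has family 2 and the right one family 1, or if they have the same family and at least one is a shock.

Third, \eqref{hyp} generates a semigroup $S_t$ of entropy solutions, on a domain containing all functions in $v_*+L^1$ of small total variation \cite[Chapters 8, 9]{Br}. It is Lipschitz in $L^1$, uniformly in time. On step functions and for short times it is obtained by solving Riemann problems. For every Lipschitz path $\psi$ in its domain, \cite[Theorem 2.9]{Br} gives
\begin{equation}\label{errorformula}
\|\psi(t_1)-S_{t_1-t_0}\psi(t_0)\|_{L^1}\le C\int_{t_0}^{t_1}\liminf_{\tau\to0+}\frac{\|\psi(t+\tau)-S_\tau\psi(t)\|_{L^1}}\tau\,dt .
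\end{equation}

\subsection{Rarefaction fronts}

\begin{lemma}\label{lem:rar}
Assume {\rm(N)} and {\rm(R)}. Let $v_+=\Psi_i(s)v_-$, with $v_-$ near $v_*$ and $s>0$ small. There is $\sigma\in(\lambda_i(v_-),\lambda_i(v_+))$ such that
\[
(q-\sigma\eta)(v|v_+)-(q-\sigma\eta)(v|v_-)\le Cs^3\qquad\text{for all }v\in\cV .
\]
\end{lemma}

\begin{proof}
In the $w$-plane the rarefaction curve has tangent $\ell_i$. By Cauchy's mean value theorem, $w_+-w_-=\hat s\,\ell_i(\hat v)$ for an interior point $\hat v$ of the curve, and $\hat s>0$ since $s$ is small. Take $\sigma=\lambda_i(\hat v)$. Up to a constant independent of $v$, the left side equals $-(w_+-w_-)\cdot(f(v)-\sigma v)$. This in turn equals $-\hat s\,\ell_i(\hat v)\cdot f(v|\hat v)$ up to a constant. By (R), the maximum is attained at $v=\hat v$. Along the curve, $(q-\sigma\eta)(\,\cdot\,|v_\pm)$ has derivative $(\lambda_i-\sigma)(w-w_\pm)\cdot r_i=O(s^2)$, so its value at $\hat v$ is $O(s^3)$.
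\end{proof}

We move a rarefaction front with this speed and give it weights $a_-=a_+\in[1,2]$. Its corrector is
\[
\cC=-\frac1h\int_J\int_\xi^XK(v)\,dx\,d\xi .
\]
Here $K$ is affine in $v$, so $\cJ+d\cC/dt$ is the average of $a_+(\cP_+-\cP_-)$ over $J$. Therefore
\begin{equation}\label{rar}
\cJ+\frac{d\cC}{dt}\le Cs^3+\frac{C\eps s}h\int_Jm|\Pi w_x|\,dx,\qquad
|\cC|+\int_J|K|\,dx\le Cs\int_J(1+|v|)\,dx .
\end{equation}

\subsection{The convergence theorem}

\begin{theorem}\label{thm:BV}
Let $n=2$ and assume {\rm(N), (A), (B), (C), (R)}. There is $\delta>0$ with the following property. Let $\bv_0$ have total variation at most $\delta$ and equal $v_*$ outside $[-R,R]$, and let $\bv(t)=S_t\bv_0$. Let $0<\eps\le1$, and let $v^\eps$ be a classical solution of \eqref{visc} on $[0,T]$ with
\[
E_0=\int_\R\eta(v^\eps(0)|\bv_0)\,dx\le1 .
\]
Then, with $\alpha=1/(16p'+2)$,
\[
\sup_{t\le T}\int_\R\eta(v^\eps(t)|\bv(t))\,dx\le C\big(E_0^{1/2}+\eps^\alpha\big).
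\]
The constant $C$ depends only on the system, $v_*$, $R$ and $T$.
\end{theorem}

\begin{proof}
Fix $\Lambda$ so that Proposition \ref{prop} holds for both families. Then take $\delta$ small, depending on $\Lambda$. By \eqref{local} and \eqref{triangle},
\begin{equation}\label{apriori}
\sup_{t\le T}\int\eta(v|v_*)\,dx\le C .
\end{equation}
So we may assume that $\kappa:=E_0^{1/2}+\eps^\alpha$ is small. Set
\[
h=\kappa^{8p'},\qquad\omega=\kappa^2,\qquad R_1=C_1/\kappa,
\]
where $C_1$ will be chosen in Step 4. We assume $\kappa\le1/C_1$. Note that $\eps\le h^2\kappa^2$, so Proposition \ref{prop} applies to shocks of strength at least $\kappa^3$. By (A) and \eqref{apriori},
\begin{equation}\label{equi}
\int_J(1+|v|)\,dx\le C\kappa^8\qquad\text{for every interval }J\text{ of length at most }2h .
\end{equation}
We prove the estimate at a fixed time $t_1\in(0,T]$.

\medskip
{\bf Step 1. Configurations and interactions.} A configuration is a list of fronts with families $i_k$, signed strengths $s_k$ and positions $X_1\le\dots\le X_M$, all in $(-R_1,R_1)$. Its states are $\psi_0=v_*$ and $\psi_k=\Psi_{i_k}(s_k)\psi_{k-1}$. Let $\psi^\flat$ be the corresponding step function on $x<R_1$, continued by $v_*$ on $x>R_1$. Let $\psi$ agree with $\psi^\flat$ except on $[R_1,R_1+1]$, where it passes linearly from $\psi_M$ to $v_*$.

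Write $\mathsf V=\sum|s_k|$, and let $\mathsf Q$ be the sum of $|s_js_k|$ over approaching pairs. Following \cite{CKrV}, we build the weight from these quantities. Between the fronts $k$ and $k+1$ it equals
\[
a=\exp\bigg\{\Lambda\Big(\sum_{j>k,\ i_j=1}(s_j)_-+\sum_{j\le k,\ i_j=2}(s_j)_-+2C_0\mathsf Q\Big)\bigg\},\qquad s_-=\max(-s,0).
\]
It has the jumps required by Proposition \ref{prop} at shocks, and no jumps at rarefactions. Put $\cE=\int a\,\eta(v|\psi)\,dx$.

To \emph{reduce} a configuration, we delete every wave with $|s|<\kappa^3$, including waves of zero strength. We also split every rarefaction with $s>2\kappa$ into $\lceil s/\kappa\rceil$ equal fronts at the same position. A deletion leaves the other strengths unchanged, and it changes the states to its right by $O(\kappa^3)$.

For the initial configuration, approximate $\bv_0$ uniformly within $\kappa$ by a step function that equals $v_*$ outside $[-R,R]$, has variation at most $\delta$, and has at most $C/\kappa$ jumps. Resolve each jump into its two waves, and reduce.

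In an \emph{interaction}, two adjacent approaching fronts are replaced by the two waves that solve the Riemann problem between the outer states, and the result is reduced. The new fronts are placed at the position of the left incoming front, unless both incoming fronts have family 2. In that case they are placed at the position of the right one.

By \eqref{glimm} and the usual argument of Glimm, $\mathsf V\le C\delta$ throughout, and an interaction lowers $\mathsf Q$ by at least $\frac12|s's''|$. Reduction increases neither quantity. For small $\delta$, all shocks therefore satisfy $\varsigma\le\Lambda^{-2}$, and $1\le a\le2$. We record three further consequences.
\begin{enumerate}
\item[(i)] \emph{There are at most $C\kappa^{-6}$ interactions.} Indeed, each lowers $\mathsf Q$ by at least $\kappa^6/2$.
\item[(ii)] \emph{There are at most $C/\kappa$ deletions.} The quantity $\sum(s_k-\kappa)_++2C_0\mathsf Q$ never increases, by \eqref{glimm} and because two rarefactions of one family do not interact. A splitting into $j$ pieces lowers it by at least $(j-1)\kappa/2$. Hence splittings add at most $C/\kappa$ fronts in all. Solving a Riemann problem replaces two fronts by two, and each deletion removes one, which proves the claim. It follows that $|\psi_M-v_*|\le C\kappa^2$.
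\item[(iii)] \emph{An interaction does not increase $a$ at any point.} An incoming 1-front is never moved to the right, nor an incoming 2-front to the left. The sums in the exponent therefore grow by at most $C_0|s's''|$, and the decrease of $2C_0\mathsf Q$ compensates for this.
\end{enumerate}

{\bf Step 2. The evolution.} Starting at $t=0$, we repeat the following cycle.
\begin{enumerate}
\item[(a)] While some adjacent approaching fronts are at distance at most $2h$, let one such pair interact. No time elapses.
\item[(b)] Move the rarefactions with the speeds of Lemma \ref{lem:rar}. Move each shock along a solution of $\dot X_k=\sigma_k+V_k(t,X_k)$ from Proposition \ref{prop}. Stop when some adjacent approaching pair reaches distance $2h$, or when $t=t_1$.
\item[(c)] Displace every 1-front by $-h$ and every 2-front by $+h$. If $t=t_1$, stop.
\end{enumerate}
In (b), adjacent fronts that are not approaching move strictly apart. For rarefactions of one family this follows from Lemma \ref{lem:rar}. For a 1-front to the left of a 2-front it follows from the one-sided bounds on $V_k$. Operation (c) also preserves the order, and it does not increase the distance of the pair that stopped (b). Each cycle but the last is thus followed by an interaction, so there are at most $C\kappa^{-6}$ cycles. For now we run the construction only while all fronts lie in $(-R_1+1,R_1-1)$.

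During (b), the interior of the slot of a shock meets no other slot. Consider a 1-shock with index $k$. Its left neighbor, if any, approaches it, so all earlier slots lie to the left of $X_k-h$. Later 2-fronts have their slots to the right of $X_k$. The first later 1-front is approached by its left neighbor, so it lies at or to the right of $X_k+2h$. The case of a 2-shock is symmetric. Slots of rarefactions may overlap one another.

\medskip
{\bf Step 3. The entropy estimate.} During (b) we differentiate $\cE+\sum_k\cC_k$. We use \eqref{step}, with the additional term \eqref{extra} on $[R_1,R_1+1]$. Each shock uses only the dissipation in its own slot, through \eqref{contr}.

For the rarefactions we use \eqref{rar}. We have $\sum s_k^3\le C\kappa^2$. With $\Theta=\sum s_k\mathbf 1_{J_k}\le1$, the sum being over rarefactions, their viscous terms are bounded by
\[
\frac{C\eps}h\int\Theta\,m|\Pi w_x|\,dx\le\eps\int_{\{\Theta>0\}}w_x\cdot\cB w_x\,dx+\frac{C\eps}{h^2}\int\Theta\,m\,dx .
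\]
The dissipation absorbs the first term. The second is at most $C\kappa^2$, by (B) and \eqref{apriori}. On $[R_1,R_1+1]$ we have $|\psi_x|\le C\kappa^2$. After the same absorption, (A) and \eqref{apriori} bound the contribution of \eqref{extra} by $C\kappa^2$. Hence
\begin{equation}\label{stage}
\frac d{dt}\Big(\cE+\sum_k\cC_k\Big)+c\sum_{\rm shocks}|s_k|N(V_k)\le C\kappa^2 .
\end{equation}

At the start of (b), $\sum\cC_k\le C\kappa^8$ by \eqref{size}, \eqref{rar} and \eqref{equi}. For $x<R_1$ the integrand of $\cE$ is
\[
a(R_1)\eta(v|\psi_M)+\sum_k\mathbf 1_{\{x<X_k\}}K_k(v).
\]
So (c) changes $\cE$ by $-\int_{J_k}K_k$ for each 1-front and by $+\int_{J_k}K_k$ for each 2-front. By the same three estimates, the value of $\cE$ after (c) is at most the value of $\cE+\sum\cC_k$ before it, plus $C\kappa^8$.

Before reduction, an interaction changes $\psi$ only on an interval of length at most $2h$. By (iii) and \eqref{equi}, it raises $\cE$ by at most $C\kappa^8$. In view of (i), all the costs of order $\kappa^8$ add up to at most $C\kappa^2$.

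A deletion does not increase $a$, and it changes $\psi$ by $O(\kappa^3)$ on a set of length at most $3R_1$. By \eqref{triangle} with $\tau=\kappa$, it replaces $\cE$ by at most $(1+C\kappa)\cE+C\kappa^5R_1$. By (ii), all deletions together cost a bounded factor and an additive term $C\kappa^4R_1\le C\kappa^2$. Initially
\[
\cE\le C\big(E_0+\|\psi-\bv_0\|_{L^2}^2\big)\le C\kappa^2 .
\]
We conclude that, if the construction is stopped at any time $t$ and (c) is applied, then
\begin{equation}\label{total}
\cE+\int_0^t\sum_{\rm shocks}|s_k|N(V_k)\,d\tau\le C\kappa^2,
\end{equation}
with $C$ independent of $C_1$.

\medskip
{\bf Step 4. Confinement of the fronts.} Interactions do not increase $\max|X_k|$, and the operations (c) increase it by at most $Ch\kappa^{-6}\le1$ in all. During (b), $|\dot X_k|\le C+N(V_k)$ for shocks and $|\dot X_k|\le C$ for rarefactions. Since $|s_k|\ge\kappa^3$, \eqref{total} gives
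\[
\max_k|X_k|\le R+1+CT+C\kappa^{-3}\kappa^2\le C_2/\kappa,
\]
with $C_2\ge1$ independent of $C_1$. Choose $C_1=4C_2$. The fronts then stay well inside the permitted interval, and the construction reaches $t_1$.

\medskip
{\bf Step 5. Comparison with $\bv$.} We apply \eqref{errorformula} to $\psi^\flat$ on each interval (b). A shock contributes at most $C|s_k||V_k|$ to the integrand, and a rarefaction at most $Cs_k^2$. The jump at $R_1$ contributes at most $C\kappa^2$. We have $\sum s_k^2\le C\kappa$ over the rarefactions. By $|V|\le N(V)+N(V)^{1/2}$, the Cauchy--Schwarz inequality and \eqref{total},
\[
\int_0^{t_1}\sum_{\rm shocks}|s_k||V_k|\,dt\le C\kappa .
\]
The instantaneous changes of $\psi^\flat$ have total $L^1$ norm at most $Ch\kappa^{-6}+C\kappa^{-1}\kappa^3R_1\le C\kappa$. The initial error $\|\psi^\flat(0)-\bv_0\|_{L^1}$ is also at most $C\kappa$. The Lipschitz property of $S_t$ now gives $\|\psi(t_1)-\bv(t_1)\|_{L^1}\le C\kappa$. Both functions take values in $\cU$. So \eqref{triangle} and \eqref{total} yield
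\[
\int\eta(v(t_1)|\bv(t_1))\,dx\le C\cE+C\|\psi(t_1)-\bv(t_1)\|_{L^2}^2\le C\kappa .\qedhere
\]
\end{proof}

\begin{remark}
The exponent $1/2$ cannot be increased, for the reason familiar from the inviscid theory \cite{CFK}. Let $\bv_0$ consist, on $(-1,1)$, of one shock at the origin. Obtain $\hat v_0$ by replacing the state on $(0,1)$ with the state that increases the strength of this shock by $\tau$. The relative entropy of $\hat v_0$ with respect to $\bv_0$ is $O(\tau^2)$, while the two shock speeds differ by at least $c\tau$. At a small fixed time, the relative entropy of the two inviscid solutions is therefore at least $c\tau$. By Theorem \ref{thm:BV}, viscous solutions whose data approximate $\hat v_0$ converge to $S_t\hat v_0$. Whenever such solutions exist, as in the next section, they exclude any larger exponent.
\end{remark}

\begin{remark}
For the identity viscosity matrix, Bressan and Yang \cite{BY} obtained the $L^1$ rate $\sqrt\eps\,|\log\eps|$. We do not know whether it holds under the present hypotheses. The restriction to $n=2$ comes mainly from Step 2 of Lemma \ref{lem:core}: for an intermediate family the matrix $S$ is indefinite.
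\end{remark}

\section{Application to viscous isentropic gases}\label{sec:gas}

In Eulerian coordinates, the density $\rho>0$ and velocity $\su$ satisfy
\begin{equation}\label{NS}
\rho_t+(\rho\su)_x=0,\qquad(\rho\su)_t+(\rho\su^2+P)_x=\eps\,(m(\rho)\su_x)_x,\qquad P=\rho^\gamma,\quad\gamma>1 .
\end{equation}
We assume that $m$ is smooth and that
\begin{equation}\label{mu}
0<c\le m(\rho)\le C(1+\rho^\gamma).
\end{equation}
Take $v=(\rho,\rho\su)$ and $\eta=\frac12\rho\su^2+P/(\gamma-1)$. The second component of $w$ is $\su$. So \eqref{NS} has the form \eqref{visc}, with $\cB=\operatorname{diag}(0,m)$ and $\Pi=\operatorname{diag}(0,1)$. Writing $P(\rho|\bar\rho)=P-\bar P-P'(\bar\rho)(\rho-\bar\rho)\ge0$, one computes
\begin{gather*}
\eta(v|\bv)=\tfrac12\rho(\su-\bar\su)^2+\frac{P(\rho|\bar\rho)}{\gamma-1},\qquad
f(v|\bv)=\big(0,\ \rho(\su-\bar\su)^2+P(\rho|\bar\rho)\big),\\
q(v|\bv)=\su\,\eta(v|\bv)+(\su-\bar\su)(P-\bar P).
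\end{gather*}

Hypothesis (A) holds with $p=2\gamma/(\gamma+1)$, since $|\rho\su|^p\le\rho\su^2+\rho^\gamma$. Hypothesis (B) follows from \eqref{mu}.

The speeds are $\lambda_{1,2}=\su\mp\sqrt{P'}$. Along the integral curves of either family, $d\lambda_i=\frac{\gamma+1}2d\su$. This proves (N). It also shows that the second component of $\ell_i$ is $2/(\gamma+1)>0$, which gives (R).

Finally $|P-\bar P|\le C(\eta^{1/2}+\eta)$, where $\eta=\eta(v|\bv)$. For every $\tau>0$ we thus have
\[
|q(v|\bv)-\bar\su\,\eta|\le C|\su-\bar\su|(\eta^{1/2}+\eta)\le\tau\eta+C_\tau|\su-\bar\su|^2(1+\eta).
\]
Since $\lambda_1(v_*)<\su_*<\lambda_2(v_*)$, this is (C) when $\tau$ and $\cU$ are small. Theorem \ref{thm:BV} therefore has the following consequence.

\begin{corollary}\label{cor:NS}
Let $\gamma>1$ and $\rho_*>0$, and assume \eqref{mu}. Let $(\bar\rho,\bar\rho\bar\su)$ be the semigroup solution of the isentropic Euler equations for data of sufficiently small total variation, equal to $(\rho_*,\rho_*\su_*)$ outside a bounded interval. Then classical solutions of \eqref{NS} with $\eps\le1$ and initial relative entropy $E_0\le1$ satisfy
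\[
\sup_{t\le T}\int_\R\Big[\rho^\eps(\su^\eps-\bar\su)^2+P(\rho^\eps|\bar\rho)\Big]dx\le C\Big(E_0^{1/2}+\eps^{\frac{\gamma-1}{34\gamma-2}}\Big).
\]
\end{corollary}

For constant $m$, classical solutions exist for all time when the data are smooth, have positive density and are constant outside a bounded interval; see \cite{Ka,MeV}. Mollifications of the Euler data are thus admissible, and the entire family of Navier--Stokes solutions converges to the $BV$ solution. No bound on derivatives of the initial density enters the estimate.

\appendix
\section{Auxiliary lemmas}\label{app}

\begin{lemma}\label{lem:rel}
Assume {\rm(A)} and {\rm(B)}. For $v\in\cV$, $\bv\in\cU$ and $\eta=\eta(v|\bv)$, we have $\eta\ge c\min(|v-\bv|^2,|v-\bv|)$ and
\begin{gather*}
|v-\bv|+|f(v)-f(\bv)|\le C(\eta^{1/2}+\eta),\qquad|f(v|\bv)|\le C\eta,\qquad m(v)\le C(1+\eta),\\
|\cB(v)-\cB(\bv)|^2\le Cm(v)\eta,\qquad|\Pi w(v|\bv)|\le C\big(\eta+|\Pi(w-\bw)|^2\big).
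\end{gather*}
If also $\hat v\in\cU$, $0<\tau\le1$ and $|\hat v-\bv|\le C\tau$, then
\begin{equation}\label{triangle}
\eta(v|\hat v)\le(1+C\tau)\,\eta(v|\bv)+C\tau^{-1}|\hat v-\bv|^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $|v-\bv|$ is below a small fixed constant, the first group of inequalities follows from Taylor's formula. Otherwise, convexity along the segment from $\bv$ to $v$ gives $\eta\ge c|v-\bv|\ge c'$. The difference $\eta(v|v_*)-\eta$ is affine in $v$ with bounded coefficients, so $1+\eta(v|v_*)\le C\eta$. The inequalities then follow from (A), (B) and $|\Pi(w-\bw)|\le1+|\Pi(w-\bw)|^2$. For \eqref{triangle}, apply Young's inequality to
\[
\eta(v|\hat v)=\eta(v|\bv)+\eta(\bv|\hat v)+(\bw-\hat w)\cdot(v-\bv).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:auto}
If $\cV=\R^n$ and $\Pi=I$, then {\rm(N)}, {\rm(A)} and {\rm(B)} imply {\rm(C)}.
\end{lemma}

\begin{proof}
By (A), $\eta$ is superlinear, so $\nabla\eta$ is a diffeomorphism of $\R^n$. Let $z=w-\bw$, and let $v_\tau$ correspond to $\bw+\tau z$. The function $\eta(v_\tau|\bv)$ increases on $[0,1]$. Integrating $\del_\tau q(v_\tau|\bv)=\tau z\cdot\del_\tau f(v_\tau)$ by parts gives
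\[
q(v|\bv)=\int_0^1z\cdot\big(f(v)-f(v_\tau)\big)d\tau .
\]
Also $\eta=\eta(v|\bv)\le z\cdot(v-\bv)$. By Lemma \ref{lem:rel},
\[
|q(v|\bv)|+\eta\le C|z|(\eta^{1/2}+\eta)\le\tfrac12\eta+C|z|^2(1+\eta).
\]
Thus (C) holds with any admissible $c_\pm$.
\end{proof}

The first inequality below is classical. The second gives the limiting form of the nonlinear Poincar\'e inequality of Kang and Vasseur \cite{KV}, for which we include a short proof.

\begin{lemma}\label{lem:poinc}
Let $U\in H^1_{\rm loc}(0,1)$ satisfy $\mathsf D=\int_0^1\phi U'^2<\infty$, and let $\bar U=\int_0^1U$. Then $\int_0^1(U-\bar U)^2\le\mathsf D/2$. If $\int_0^1U^2=1$, then also $\int_0^1U^3\le1+\sqrt2\,\mathsf D$.
\end{lemma}

\begin{proof}
We have $|U|\le C\sqrt L$, so all the integrals converge. Integrating $|U(y)-U(x)|^2\le(y-x)\int_x^yU'^2$ over $x<y$ gives the first inequality.

For a locally absolutely continuous $F$ with $\int\sqrt\phi\,|F'|<\infty$, we have
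\[
F(y)-\bar F=\int_0^1F'(t)\big(\mathbf 1_{\{t<y\}}-(1-t)\big)dt .
\]
The kernel has norm $\sqrt{\phi(t)}$ in $L^2(dy)$. Minkowski's inequality with $F=U^2$ gives
\[
\|U^2-1\|_{L^2}\le2\int_0^1\sqrt\phi\,|UU'|\le2\sqrt{\mathsf D}.
\]
Since $\bar U\le1$, it follows that
\[
\int_0^1U^3=\bar U+\int_0^1(U^2-1)(U-\bar U)\le1+2\sqrt{\mathsf D}\,\sqrt{\mathsf D/2}.\qedhere
\]
\end{proof}

\end{document}
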